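\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\diam{diam}
\DeclareMathOperator\re{Re}
\DeclareMathOperator\im{Im}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem*{oldthm}{Theorem}
\numberwithin{equation}{section}

\begin{document}
\title[Strong asymptotics for extremal coefficients]
{Strong asymptotics for the extremal coefficients and integral means of univalent functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $B_n$ be the largest value of $|b_n|$ in the class $\Sigma$ of univalent functions $w+b_1/w+b_2/w^2+\cdots$, $|w|>1$. Carleson and Jones showed in 1992 that $B_n=n^{\gamma-1+o(1)}$ for an absolute constant $\gamma$. We prove that
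$$B_n\sim C\,n^{\gamma-1},\qquad 0<C<\infty,$$
and obtain the same law for bounded univalent functions. We also prove that, for every real $t<2$, the largest integral mean of $|f'|^t$ on $|w|=r$, $f\in\Sigma$, is asymptotic to a positive constant times a power of $r-1$. The proof combines a transplantation of boundary pieces between nearly extremal domains with a quasiconformal change of scale. Applications concern the length of Green lines and the Bergman shift operator.
\end{abstract}
\maketitle

\section{Introduction and main results}

Let $\Sigma$ denote the class of univalent functions
$$f(w)=w+\frac{b_1}{w}+\frac{b_2}{w^2}+\cdots,\qquad w\in\Delta:=\{|w|>1\}.$$
(The constant term plays no role and is taken to be zero.) Let $S_1$ denote the class of univalent maps $f(w)=a_1w+a_2w^2+\cdots$ of the unit disk $\D$ into itself. The coefficient problem for these classes asks for the behaviour of
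$$B_n:=\sup_{f\in\Sigma}|b_n|\qquad\text{and}\qquad A_n:=\sup_{f\in S_1}|a_n|.$$
It is tied to the \emph{universal integral means spectrum}
\begin{equation}\label{eq:beta}
\beta(t):=\limsup_{r\to1+}\frac{1}{|\log(r-1)|}\,\log\sup_{f\in\Sigma}\int_0^{2\pi}|f'(re^{ix})|^t\,dx,\qquad t\in\mathbb R,
\end{equation}
and in particular to the \emph{Carleson--Jones constant} $\gamma:=\beta(1)$.

Our starting point is the work of Stylianopoulos \cite{St} on Bergman polynomials. There the error in Carleman's formula is bounded from below in terms of the coefficients $b_n$ of the exterior conformal map, and the sharp order of $b_n$ is found for piecewise analytic boundaries without cusps. Here we determine the asymptotic form of the answer for the whole class $\Sigma$, where nearly extremal boundaries are fractal.

We prove three theorems.

\begin{theorem}\label{thm:sigma}
There is a constant $0<C_\Sigma<\infty$ such that
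$$B_n=C_\Sigma\,n^{\gamma-1}\{1+o(1)\},\qquad n\to\infty.$$
\end{theorem}

\begin{theorem}\label{thm:bounded}
There is a constant $0<C_{S_1}<\infty$ such that
$$A_n=C_{S_1}\,n^{\gamma-1}\{1+o(1)\},\qquad n\to\infty.$$
\end{theorem}

\begin{theorem}\label{thm:means}
For every real $t<2$, the limit
$$\lim_{r\to1+}\,(r-1)^{\beta(t)}\sup_{f\in\Sigma}\int_0^{2\pi}|f'(re^{ix})|^t\,dx$$
exists, and is finite and positive. For $0<t<2$ the same holds in the class $S_1$, with $r\to1-$ and the factor $(1-r)^{\beta(t)}$.
\end{theorem}

These statements exclude any slowly varying correction, such as a power of $\log n$. They also exclude bounded oscillation in $\log n$, which one might expect of self-similar extremals. The proofs do not evaluate $\gamma$ or the limits, and they give no rate of convergence.

The area theorem gives $A_n,B_n\le n^{-1/2}$, and Clunie and Pommerenke \cite{CP} showed that this exponent is not sharp. In the other direction, Littlewood \cite{Li} and Clunie \cite{Cl} proved that $nA_n$ and $nB_n$, respectively, are unbounded. The basic structural result is the following.

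\begin{oldthm}[Carleson and Jones \cite{CJ}]
Both $A_n$ and $B_n$ equal $n^{\gamma-1+o(1)}$. Moreover, $c_1B_n\le A_n\le c_2B_n\log^2n$ for $n\ge2$.
\end{oldthm}

Later work has concentrated on the exponent. Makarov \cite{Ma99} developed the general theory of the spectrum, and showed that \eqref{eq:beta} is also the supremum of the growth exponents of individual functions. Hedenmalm and Shimorin \cite{HS} improved the upper bounds, and Beliaev and Smirnov \cite{BS} proved that $\gamma>0.23$. Following the recent proof of Brennan's conjecture \cite{OA}, Binder, Ivrii, Prause and Smirnov \cite{BIPS} showed that $\gamma<1/4$. Theorems \ref{thm:sigma} and \ref{thm:bounded} pass from the exponent to the strong asymptotics. They are the counterparts of Hayman's theorem \cite{Ha}, proved long before the Bieberbach conjecture, that $n^{-1}\max|a_n|$ converges in the class $S$ of all normalized univalent functions in $\D$.

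Several ingredients come from earlier work. Composition with a root transform (Lemma \ref{lem:upper}) is the construction of \cite{Po67,BS}. The weight that we attach to a square is that of the packing spectrum \cite{Ma99}. Adjusting phases by a self-map of the domain of definition is an idea of \cite{CJ}; in Section \ref{sec:main} we refine it so that no constant factor is lost. The use of holomorphic families of quasiconformal maps to control scaling factors goes back to Astala \cite{As}. The new steps are a localization lemma for subharmonic functions, a transplantation whose error does not depend on the number of scales transplanted, and an asymptotic convexity inequality.

Section \ref{sec:prelim} fixes the notation and states three auxiliary theorems. These are proved in Sections \ref{sec:local}, \ref{sec:trans} and \ref{sec:scale}, respectively. The main theorems are deduced in Section \ref{sec:main}, and Section \ref{sec:appl} contains applications.

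\section{Preliminary results}\label{sec:prelim}

\subsection{Notation and classical estimates}
The case $t=0$ is trivial. Throughout, either $\cF=\Sigma$ and $t<2$, $t\ne0$, or $\cF=S_1$ and $0<t<2$. We put
$$\beta:=\beta(t),\qquad\tau:=\beta+1-t.$$
It is known that
\begin{equation}\label{eq:positive}
\beta>0\qquad\text{and}\qquad\tau>0.
\end{equation}
Indeed, $\beta(\cdot)$ is convex, $\beta(0)=0$ and $\beta(2)=1$. For small $s>0$ there are examples showing that $\beta(\pm s)\ge cs^2$ and $\beta(2-s)\ge1-s+cs^2$; see \cite[Ch.~8]{Po92} and \cite{JM,Ma99}. We use nothing else about the values of the spectrum.

The letters $c,C$ denote positive constants that may change from line to line. They may depend on $t$, and on $\Theta$ and $\delta$ introduced below. We write $D(a,r)$ for an open disk, and $kD$, $kQ$ for concentric dilates of disks and squares.

For $z=x+iy$ in the upper half-plane $\HH$, set $F(z):=f(e^{-iz})$ if $f\in\Sigma$, and $F(z):=f(e^{iz})$ if $f\in S_1$. Let $K\subset\mathbb C$ be the set omitted by $f$. It is closed and connected, and $\diam K\ge2$. Put $\Omega:=\mathbb C\setminus K$ and $d(w):=\dist(w,K)$. The Green function $G$ is given by $G(F(z))=y$, and is extended by zero to $K$. Away from its pole, which is $\infty$ or $0$, it is continuous and subharmonic. We use the same notation for the maps $af+b$. Finally, with $dA$ denoting area,
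$$I(f,y):=\int_0^{2\pi}|F'(x+iy)|^t\,dx,\qquad d\nu:=d(w)^{t-2}\,dA(w)\quad\text{on }\Omega.$$

For $y$ in a bounded range, the Koebe distortion theorems give
\begin{equation}\label{eq:koebe}
d(F(z))\asymp y|F'(z)|,\qquad|F''(z)/F'(z)|\le C/y,\qquad|F(z)|\le C.
\end{equation}
Hence $I(f,y)\asymp I(f,y')$ when $y\asymp y'$, and
\begin{equation}\label{eq:nuI}
\nu(\{y_1<G\le y_2\})\asymp\int_{y_1}^{y_2}y^{t-2}I(f,y)\,dy.
\end{equation}
For $\delta>0$, let $\cF_\delta:=\Sigma$ if $\cF=\Sigma$, and $\cF_\delta:=\{f\in S_1:|f'(0)|\ge\delta\}$ otherwise. Then
\begin{equation}\label{eq:dlow}
|F'(x+i)|\asymp1,\qquad d\ge c\min\{G,1\}^2,\qquad f\in\cF_\delta.
\end{equation}

We need two more classical estimates. The first is Beurling's \cite[Ch.~III]{GM}. Let $K$ be closed and connected, with $a\in K\not\subset D(a,R)$. If $v\ge0$ is continuous and subharmonic in $D(a,R)$ and vanishes on $K$, then
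\begin{equation}\label{eq:beurling}
v(w)\le C\Bigl(\frac{|w-a|}{R}\Bigr)^{1/2}\sup_{D(a,R)}v.
\end{equation}
The second is Makarov's estimate for Bloch functions \cite{Ma90}, that is, Azuma's inequality for the dyadic martingale of $\log F'$. If $0<2y\le y'\le1$, $a>0$, and $R$ is an interval of length $y'$, then
\begin{equation}\label{eq:makarov}
\Bigl|\Bigl\{x\in R:\Bigl|\log\frac{|F'(x+iy)|}{|F'(x+iy')|}\Bigr|\ge a\log\frac{y'}{y}\Bigr\}\Bigr|\le C\Bigl(\frac y{y'}\Bigr)^{ca^2}|R|.
\end{equation}

\subsection{Local functionals}
For $y\le1$, the function
$$F_z(\zeta):=\frac{F(z+y\zeta)-F(z)}{yF'(z)},\qquad\zeta\in\D,$$
belongs to the compact class $S$. Fix a continuous function $\Theta\ge0$ on $S\times(0,\infty)$ that vanishes unless its second argument lies in $(1,2)$. For $0<\eps\le1/2$ define
\begin{equation}\label{eq:J}
J(f,\eps):=\eps^{\beta-1}\int_0^{2\pi}\!\!\int_\eps^{2\eps}|F'(z)|^t\,\Theta(F_z,y/\eps)\,dy\,dx.
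\end{equation}
Note that $J(af+b,\eps)=|a|^tJ(f,\eps)$, and that $J(f,\eps)\le C\eps^\beta I(f,\eps)$. The substitution $w=F(z)$ gives
\begin{equation}\label{eq:Xi}
J(f,\eps)=\eps^\tau\int_\Omega\Xi\,d\nu,\qquad\Xi(w):=\Theta\Bigl(F_z,\frac{G(w)}\eps\Bigr)\Bigl(\frac{d(w)|\nabla G(w)|}{\eps}\Bigr)^{2-t}.
\end{equation}
The density $\Xi$ is bounded by a constant, vanishes outside $\{\eps<G<2\eps\}$, and is invariant under the maps $w\mapsto aw+b$.

\begin{lemma}\label{lem:stable}
For every $\eta>0$ there is $\eta'>0$ with the following property. Let $(G,\eps)$ and $(\widetilde G,\tilde\eps)$ correspond to two domains containing a point $w$, with $d(w)=\tilde d(w)$. If $|\widetilde G/\tilde\eps-G/\eps|\le\eta'$ in $D(w,d(w)/2)$, then $\widetilde\Xi(w)\ge\Xi(w)-\eta$.
\end{lemma}

\begin{proof}
We may assume that $1<G(w)/\eps<2$. Then $u(\zeta):=G(w+d(w)\zeta)/\eps$ lies in a compact family of positive harmonic functions in $\D$, and $|\nabla u(0)|\asymp1$. Locally, $F^{-1}$ is an analytic function with imaginary part $G$. So each Taylor coefficient of $F_z$ is a continuous function of finitely many derivatives of $u$ at $0$. The lemma follows, because $\Theta$ is uniformly continuous and the topology of $S$ is that of coefficientwise convergence.
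\end{proof}

\subsection{Three auxiliary theorems}
The first one concerns orders of magnitude.

\begin{theorem}\label{thm:order}
\textup{(i)} $I(f,y)\le Cy^{-\beta}$ for all $f\in\cF$ and $0<y\le1$.

\textup{(ii)} In the class $S_1$, $\sup_{y\le1}y^\beta I(f,y)\to0$ uniformly as $f'(0)\to0$.

\textup{(iii)} $\limsup_{y\to0}\,y^\beta\sup_{f\in\cF}I(f,y)>0$.
\end{theorem}

In particular, the quantities
$$m(\eps):=\sup_{f\in\cF}J(f,\eps),\qquad\overline m:=\limsup_{\eps\to0}m(\eps)$$
are bounded. The second theorem says that the scales at which $m$ is nearly $\overline m$ have bounded gaps in $\log\eps$.

\begin{theorem}\label{thm:gaps}
For every $\eta>0$ there is $L$ such that, for every sufficiently small $\eps$, some $\eps'$ with $|\log(\eps'/\eps)|\le L$ satisfies $m(\eps')\ge\overline m-\eta$.
\end{theorem}

The third one says that $m$ is asymptotically convex in $\log\eps$.

\begin{theorem}\label{thm:convex}
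Fix $L,\delta>0$. Then, uniformly for $|\phi|\le L$ and $f\in\cF_\delta$,
$$m(e^{\phi}\eps)+m(e^{-\phi}\eps)\ge2J(f,\eps)-o(1),\qquad\eps\to0.$$
\end{theorem}

\section{A localization lemma}\label{sec:local}

\subsection{The upper bound in $\Sigma$}
Put $M(y):=\sup_{f\in\Sigma}I(f,y)$.

\begin{lemma}\label{lem:upper}
For $0<y\le1$ we have $M(y)\le Cy^{-\beta}$ and $\sup_{f\in S_1}I(f,y)\ge cM(y)$.
\end{lemma}

\begin{proof}
Let $g\in\Sigma$. Its omitted set contains four points at mutual distances at least $2/3$. We can choose two of them, $a$ and $b$, so that at least half of $I(g,y)$ comes from points where $|g-a|\ge1/3$ and $|g-b|\ge1/3$. Call these points good. Define $p$ in $\Delta$ by
$$p+\frac1p=\frac{4g-2a-2b}{b-a},\qquad p(\infty)=\infty.$$
This function is univalent, assumes all values of modulus greater than an absolute constant, and never assumes two reciprocal values. Hence $|p|\ge c$. A fixed multiple $q$ of $p$ therefore satisfies $|q|\ge2$ in $\Delta$, $|q|\le C$ for $|w|\le e$, and $|q'(\infty)|\asymp1$. Since $q'/q=g'/\sqrt{(g-a)(g-b)}$, we have $|q'|\asymp|g'|$ at the good points. The function $1/q(1/w)\in S_1$ proves the second assertion.

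For $k\in\mathbb N$, the function $q_k(w):=q(w^k)^{1/k}$ maps $\Delta$ univalently into itself, commutes with the rotation by $2\pi/k$, and has $|q_k'(\infty)|\asymp1$. On $|w|=e^{y/k}$ we have $\log|q_k|\asymp1/k$ and $|q_k'(w)|\asymp|q'(w^k)|$. By \eqref{eq:koebe}, every $f\in\Sigma$ satisfies there
$$\frac1k\sum_{j=1}^k\bigl|f'\bigl(e^{2\pi ij/k}q_k(w)\bigr)\bigr|^t\asymp I(f,1/k).$$
Normalizing $f\circ q_k$ gives $M(y/k)\ge c\,M(y)M(1/k)$. Thus $(cM(1/k))^j\le cM(k^{-j})$ for all $j$. Letting $j\to\infty$ we obtain $cM(1/k)\le k^\beta$, and the first assertion follows.
\end{proof}

Fix a large absolute constant $Y\ge3$ and put
$$W(\eps):=\sup_{f\in\Sigma}\eps^\tau\nu(\{\eps<G\le Y\}),\qquad\eps>0.$$
By \eqref{eq:positive}, \eqref{eq:nuI} and Lemma \ref{lem:upper}, $W$ is bounded. Moreover $y^\beta M(y)\le CW(y)$ for $y\le1$, and $W(\eps)\to0$ as $\eps\to0$ if $y^\beta M(y)\to0$ as $y\to0$.

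\subsection{Localization}
The part of $K$ inside a disk may have many components. The next lemma shows that it nevertheless obeys the same estimate as a continuum.

\begin{lemma}\label{lem:local}
There is a bounded function $\omega$ on $(0,\infty)$, depending only on $t$, with the following property. Let $f\in\cF$ and let $D$ be a disk of radius $r\le1/8$. Let $v$ be continuous and subharmonic in $4D$, with $0\le v\le1$ and $v=0$ on $K\cap4D$. Then
$$\nu(\{v>\rho\}\cap D)\le\omega(\rho)\,\rho^{-\tau}r^t,\qquad\rho>0.$$
If $W(\eps)\to0$ as $\eps\to0$, then $\omega(\rho)\to0$ as $\rho\to0$.
\end{lemma}

\begin{proof}
We may assume that $\rho<1$. Rescale so that $D=\D$; then $\diam K\ge16$. If $K$ misses $2\D$, then $\nu(\D)\le\pi$, and a term $\pi\rho^\tau$ in $\omega$ covers this case. So assume that $K$ meets $2\D$.

\emph{Step 1: domination by Green functions.} For $j\ge0$ let $r_j:=2+2^{-j}$, and
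$$E_j:=\{w:r_{j+1}\le|w|\le r_j,\ d(w)\ge4^{-j}\}.$$
Let $Z_j$ be a maximal $\frac124^{-j}$-separated subset of $E_j$. It has at most $C16^j$ points. Let $g_\zeta$ be the Green function of the image domain of $f$, taken on the sphere, with pole at $\zeta$ and extended by zero. Since $g_\zeta\ge\log2$ within distance $\frac124^{-j}$ of $\zeta\in Z_j$, the function $\Gamma_j:=2\sum_{\zeta\in Z_j}g_\zeta$ is at least $1$ on $E_j$. Define
$$v_0:=v,\qquad s_j:=\max_{|w|\le r_j}v_j,\qquad v_{j+1}:=(v_j-s_j\Gamma_j)_+.$$
These functions are continuous and subharmonic in $4\D$, and they vanish on $K$. In addition, $v_{j+1}=0$ on $E_j$.

Every point of the annulus $r_{j+1}\le|w|\le r_j$ that is not in $E_j$ is within $4^{-j}$ of $K$. Hence \eqref{eq:beurling} gives an absolute $C_0$ such that
$$\max_{|w|\le R}v_{j+1}\le\tfrac12\max_{|w|\le R+C_04^{-j}}v_{j+1},\qquad r_{j+1}\le R\le r_j-C_04^{-j}.$$
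The annulus has width $2^{-j-1}$, so iteration gives $s_j\le C\exp(-c2^j)$. Consequently,
\begin{equation}\label{eq:dominate}
v\le C\sum_{j\ge0}\exp(-c2^j)\sum_{\zeta\in Z_j}g_\zeta\qquad\text{in }\D.
\end{equation}

\emph{Step 2: a single Green function.} For $\zeta\in Z_j$ put $T(w):=1/(w-\zeta)$. The set $K$ has a point within distance $5$ of $\zeta$ and a point at distance at least $8$. So the closure of $T(K)$ is a continuum with diameter between $c$ and $2\cdot4^j$, and it contains a point of $\D$. For $w\in\D$ we have $|T(w)|\le1$, $|T'(w)|\asymp1$, and
$$c\,d(w)\le\dist(T(w),T(K))\le4^jd(w).$$
Normalize $T(K)$ by an affine map so that it is the omitted set of a function in $\Sigma$. Then $g_\zeta$ becomes its Green function, and the image of $\D$ lies in a fixed disk. Thus $g_\zeta\le Y$ in $\D$, if $Y$ was chosen large enough. The measure $\nu$ on $\D$ is distorted by a factor at most $C4^{Cj}$. Therefore
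$$\nu(\{g_\zeta>\rho\}\cap\D)\le C4^{Cj}\rho^{-\tau}W(\rho),\qquad\rho>0.$$

By \eqref{eq:dominate}, if $v(w)>\rho$, then $g_\zeta(w)>\rho\lambda_j$ for some $j$ and some $\zeta\in Z_j$, where $\lambda_j:=c\,32^{-j}\exp(c2^j)$. Hence
$$\rho^\tau\nu(\{v>\rho\}\cap\D)\le C\sum_{j\ge0}4^{Cj}\lambda_j^{-\tau}W(\rho\lambda_j).$$
Both assertions follow, the second by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}\,\textup{(i), (ii)}]
Only $S_1$ remains, so $t>0$. Cover $\{2^{-j-1}\le|w|\le2^{-j}\}$ by boundedly many disks of radius $2^{-j-4}$ centred in it. Lemma \ref{lem:local} gives
$$\eps^\tau\nu(\{G>\eps\})\le C\sum_{j\ge0}2^{-jt}\Bigl(\sup_{|w|\ge2^{-j-2}}G\Bigr)^\tau.$$
The $j$th supremum is at most $j+2$, by the Schwarz lemma. It tends to zero with $f'(0)$, by the growth theorem. Now use \eqref{eq:nuI}.
\end{proof}

\subsection{Whitney squares}
Let $f\in\cF_\delta$ and $0<\eps\le1$. Let $0<\theta\le\theta_0$, where $\theta_0$ is a small constant. Fix a translate of the dyadic grid, and put $U:=\{G\ge\eps\}$. The maximal closed dyadic squares $Q$ with $3Q\cap U=\emptyset$ cover $\mathbb C\setminus U$. Their sides $\ell=\ell(Q)$ satisfy $\ell\le\dist(Q,U)\le C\ell$. Let $\cQ(f,\eps)$ be the finite family of those squares that meet $\{G\le\eps/2\}$ and have $\ell\le\theta$.

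Applying Lemma \ref{lem:local} to $G/\eps$, we obtain
\begin{gather}
\nu(\{G>\rho\eps\}\cap Q)\le C\omega(\rho)\rho^{-\tau}\ell(Q)^t,\qquad Q\in\cQ(f,\eps),\label{eq:inQ}\\
\nu\Bigl(\{\rho\eps<G\le\eps/2\}\setminus\bigcup_{Q\in\cQ(f,\eps)}Q\Bigr)\le C_\theta\,\omega(\rho)\rho^{-\tau}.\label{eq:outQ}
\end{gather}
For \eqref{eq:outQ}, note that the set in question lies in a fixed disk, at distance at least $\theta$ from $U$.

\begin{lemma}\label{lem:weight}
We have
\begin{equation}\label{eq:weight}
\sum_{Q\in\cQ(f,\eps)}\ell(Q)^t\le C\sum_{j\ge0}(j+1)^2\,\nu(\{2^{j-2}\eps<G\le3\})\le C\eps^{-\tau}.
\end{equation}
\end{lemma}

\begin{proof}
Given $Q$, choose $w_0$ within $C\ell$ of $Q$ with $G(w_0)=\eps$. Since $Q$ meets $\{G\le\eps/2\}$, Harnack's inequality gives $d(w_0)\le C\ell$. If $d(w_j)<\ell$, then \eqref{eq:beurling} provides $w_{j+1}$ within $C\ell$ of $w_j$ with $G(w_{j+1})=2G(w_j)$. All these points have $d\le C\theta_0$, and so $G\le1$ there by \eqref{eq:dlow}. The process therefore stops at some $j=j(Q)$, with $\ell\le d(w_j)\le C\ell$ and $G(w_j)=2^j\eps$.

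In the disk $D(w_j,\ell/2)$ we have $d\asymp\ell$ and $2^{j-2}\eps<G\le3$. Its $\nu$-measure is comparable to $\ell^t$, and it lies within $C(j+1)\ell$ of $Q$. So a point belongs to at most $C(j+1)^2$ of the disks with a given $j$. This proves the first inequality. The second follows from \eqref{eq:nuI} and Theorem \ref{thm:order}\,(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}\,\textup{(iii)}]
By Lemma \ref{lem:upper} it suffices to treat $\Sigma$. Suppose that $y^\beta M(y)\to0$. Then $\omega(\rho)\to0$. Write $W_k:=W(2^{-k})$, $k\in\mathbb Z$. Use \eqref{eq:inQ}--\eqref{eq:weight} with $\theta=\theta_0$, $\eps=2^{-k}$ and $\rho=2^{-p}$. For $k\ge0$ and $p\ge3$ this gives
$$W_{k+p}\le2^{-(p-1)\tau}W_{k+1}+C\omega(2^{-p})\Bigl\{2^{-k\tau}+\sum_{j\ge0}(j+1)^22^{-j\tau}W_{k+2-j}\Bigr\}.$$
Let $a:=\min\{\tau/2,1/p\}$ and $X_k:=\sup_{i\le k}2^{ia}W_i$. For a large fixed $p$ we get $2^{(k+p)a}W_{k+p}\le\frac12(1+X_{k+2})$. Hence $X_k$ is bounded. But then $M(y)\le Cy^{a-\beta}$, contrary to \eqref{eq:beta}.
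\end{proof}

\section{Transplantation and the proof of Theorem \ref{thm:gaps}}\label{sec:trans}

We sort the Whitney squares into finitely many types. We then show that the content of a square can be replaced by that of any other square of the same type. In this section $C$ does not depend on $\theta$, while $C_\theta$ may.

\subsection{Types}
Let $N$ be a large integer. Divide $Q\in\cQ(f,\eps)$ into $N^2$ equal closed squares, called \emph{pixels}. The \emph{type} of $Q$ consists of:
\begin{enumerate}
\item[(a)] the set of pairs of pixels $(P,P')$, with $P=P'$ allowed, that are met by a common component of $K\cap Q$;
\item[(b)] the integer parts of $NG/\eps$ at the centres of the pixels.
\end{enumerate}
For a given $N$ there are finitely many types $a$. Put
$$p_a(f,\eps):=\eps^\tau\sum_{Q\text{ of type }a}\ell(Q)^t.$$
By Lemma \ref{lem:weight}, $\sum_ap_a(f,\eps)\le C$.

Let $Q^\circ$ be the set of points of $Q$ at distance at least $\theta\ell(Q)$ from $\partial Q$. For $0<\rho\le1/4$, let $J^\circ(f,\eps,\rho)$ be the contribution of the sets $Q^\circ$, $Q\in\cQ(f,\eps)$, to the integral \eqref{eq:Xi} for $J(f,\rho\eps)$. For given $f,\eps,\rho$, the grid can be chosen so that
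\begin{equation}\label{eq:grid}
J^\circ(f,\eps,\rho)\ge J(f,\rho\eps)-C\theta-C_\theta\eps^\tau.
\end{equation}
Indeed, by \eqref{eq:outQ} the points outside the squares contribute at most $C_\theta\eps^\tau$. A point $w$ can only lie in squares of side comparable to $\dist(w,U)$. If the grid is translated by a uniformly distributed vector in $[0,1]^2$, then $w$ lies in some $Q\setminus Q^\circ$ with probability at most $C\theta$. Averaging gives \eqref{eq:grid}.

\subsection{The transplantation}

\begin{lemma}\label{lem:trans}
For every $\theta\le\theta_0$ there are $N$ and $\rho_0\in(0,1/4]$ with the following property. Let $f,f^*\in\cF_\delta$ and $\eps,\eps^*\in(0,1]$, with arbitrary grids. Then, for all $0<\rho\le\rho_0$,
$$m(\rho\eps)\ge J^\circ(f^*,\eps^*,\rho)-C\theta-C\sum_a|p_a(f,\eps)-p_a(f^*,\eps^*)|.$$
\end{lemma}

What matters is that $N$ does not depend on $\rho$.

\begin{proof}
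We take $N\ge4\theta^{-2}$ and put $\sigma:=N^{-1/2}$.

For $Q^*\in\cQ(f^*,\eps^*)$, divide the contribution of $(Q^*)^\circ$ to $J(f^*,\rho\eps^*)$ by $(\eps^*)^\tau\ell(Q^*)^t$. For each type $a$ that occurs in $\cQ(f^*,\eps^*)$, choose a square $Q_a^*$ of that type for which this ratio is largest, and call the ratio $r_a$. Put $r_a:=0$ for the other types. By \eqref{eq:inQ},
\begin{equation}\label{eq:ra}
r_a\le C,\qquad J^\circ(f^*,\eps^*,\rho)\le\sum_ar_a\,p_a(f^*,\eps^*).
\end{equation}

\emph{Step 1: the new domain.} From now on $Q$ runs over the squares of $\cQ(f,\eps)$ whose type $a$ occurs in $\cQ(f^*,\eps^*)$. Map $Q_a^*$ onto $Q$ by a dilation and a translation. This carries the omitted set of $f^*$ to a set $K_Q$, and the function $(\eps/\eps^*)G^*$ to a function $u_Q$.

By (a), $K$ and $K_Q$ meet the same pixels of $Q$. Call such a pixel \emph{marked} if it touches $\partial Q$. Let $\widehat K$ be the union of $K$ and all marked pixels; it is closed and connected. Let $\widetilde K$ be the union of the sets $K\setminus\bigcup\operatorname{int}Q$ and $K_Q\cap Q$ and all marked pixels. The sets $\widehat K$ and $\widetilde K$ coincide outside the interiors of the squares.

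We claim that $\widetilde K$ is connected. For a marked pixel $P\subset Q$, let $E_P$ be the union of $P$ and the components of $K\cap Q$ that meet $P$. Define $\widetilde E_P$ in the same way from $K_Q\cap Q$. These sets are compact and connected. Neither $K$ nor $K_Q$ is contained in $Q$, so every component of $K\cap Q$ or $K_Q\cap Q$ reaches $\partial Q$. Hence the sets $E_P$ cover $K\cap Q$, and the sets $\widetilde E_P$ cover $K_Q\cap Q$. By (a), for $P,P'\subset Q$, the sets $E_P,E_{P'}$ meet if and only if $\widetilde E_P,\widetilde E_{P'}$ meet.

Let $\chi:\widetilde K\to\{0,1\}$ be continuous. It is constant on each $\widetilde E_P$. Assign that constant to $E_P$, and keep the values of $\chi$ outside the interiors of the squares. This gives a well-defined function on $\widehat K$, which is continuous on each member of a finite closed cover. It is therefore constant, and so is $\chi$. The claim follows.

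Let $\widetilde\Omega$ be the component of the complement of $\widetilde K$ that contains the pole of $G$. It is simply connected on the sphere. Let $\widetilde G$ be its Green function with the same pole, extended by zero.

\emph{Step 2: the new Green function.} Recall that $G,u_Q\le\eps$ on $3Q$. By \eqref{eq:beurling} and the interior gradient estimate, both functions oscillate by at most $C\sigma\eps$ on each pixel. Hence $|G-u_Q|\le C\sigma\eps$ on $Q$, by (b). Also $G\le C\sigma\eps$ on $\widetilde K$, so the maximum principle gives $G\le\widetilde G+C\sigma\eps$ everywhere.

Conversely, let $s:=\sup_K\widetilde G$, so that $\widetilde G\le G+s$. Each point of $K\setminus\widetilde K$ lies in a pixel that meets $\widetilde K$. Thus \eqref{eq:beurling}, applied inside $3Q$, gives $s\le C\sigma(\eps+s)$. For large $N$ it follows that $s\le C\sigma\eps$. We have shown that
\begin{equation}\label{eq:close}
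|\widetilde G-G|\le C\sigma\eps\ \text{ everywhere},\qquad|\widetilde G-u_Q|\le C\sigma\eps\ \text{ on }Q.
\end{equation}

If $\cF=\Sigma$, then \eqref{eq:close} shows that $\widetilde K$ has capacity $1+O(\theta)$. If $\cF=S_1$, then $\widetilde\Omega\subset(1+C\theta)\D$, because the squares lie within $C\theta$ of $U\subset\D$. In both cases the conformal map $\tilde f$ onto $\widetilde\Omega$ satisfies
\begin{equation}\label{eq:normal}
m(\rho\eps)\ge J(\tilde f,\rho\eps)-C\theta.
\end{equation}

\emph{Step 3: comparison at the level $\rho\eps$.} The error in \eqref{eq:close} may be far larger than $\rho\eps$. We show that it is much smaller than $\rho\eps$ at most of the points that matter.

Fix $Q$, of type $a$ and side $\ell$. Let $d_Q$, $\nu_Q$ and $\Xi_Q$ be the quantities that belong to $K_Q$ and to $u_Q/(\rho\eps)$. Put $X:=\{w\in Q^\circ:\rho\eps<u_Q(w)<2\rho\eps\}$. By scaling and \eqref{eq:inQ},
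\begin{equation}\label{eq:X}
\rho^\tau\int_X\Xi_Q\,d\nu_Q=r_a\ell^t,\qquad\rho^\tau\nu_Q(X)\le C\ell^t.
\end{equation}

Let $Q'$ be the open square left after removing from $Q$ all pixels that touch $\partial Q$. Then $\widetilde K\cap Q'=K_Q\cap Q'$. Let $h$ be the harmonic measure of $\partial Q'$ in $Q'\setminus K_Q$, extended by zero. It is continuous and subharmonic in $Q'$. Both $\widetilde G$ and $u_Q$ are harmonic in $Q'\setminus K_Q$ and vanish on $K_Q\cap Q'$. So \eqref{eq:close} improves to
\begin{equation}\label{eq:h}
|\widetilde G-u_Q|\le C\sigma\eps\,h\qquad\text{in }Q'.
\end{equation}

Let $\Lambda>1$. Cover $Q^\circ$ by disks of radius $\theta\ell/8$ and apply Lemma \ref{lem:local}, in the original coordinates of $f^*$, to $h$. This gives the first of the estimates
$$\rho^\tau\nu_Q(\{h>\Lambda\rho\}\cap Q^\circ)\le C_\theta\Lambda^{-\tau}\ell^t,\qquad\rho^\tau\nu_Q(\{d_Q\ge\theta\ell/2\}\cap Q)\le C_\theta\rho^\tau\ell^t.$$
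The second is immediate from the definition of $\nu_Q$. Choose $\Lambda$ and $\rho_0$, depending on $\theta$, so that both bounds are at most $\theta\ell^t$. Remove these two sets from $X$, and let $w$ be one of the remaining points.

The closed disk of radius $d_Q(w)$ about $w$ lies in $Q'$. By \eqref{eq:h} and Harnack's inequality,
$$|\widetilde G-u_Q|\le C\sigma\Lambda\,\rho\eps\qquad\text{in }D(w,d_Q(w)/2).$$
We now choose $N$ so large that $C\sigma\Lambda<\min\{1,\eta'\}$, where $\eta'$ corresponds to $\eta=\theta$ in Lemma \ref{lem:stable}. Then $\widetilde G(w)>0$. Hence $w\in\widetilde\Omega$, $\tilde d(w)=d_Q(w)$, and $\widetilde\Xi(w)\ge\Xi_Q(w)-\theta$. By \eqref{eq:X}, the set $Q^\circ$ contributes at least $\eps^\tau\ell^t(r_a-C\theta)$ to $J(\tilde f,\rho\eps)$. Summing over $Q$, we get
$$J(\tilde f,\rho\eps)\ge\sum_ar_a\,p_a(f,\eps)-C\theta.$$
The lemma follows from this, \eqref{eq:ra} and \eqref{eq:normal}.
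\end{proof}

\subsection{Proof of Theorem \ref{thm:gaps}}
We may assume that $\overline m>0$. By Theorem \ref{thm:order}\,(ii) there is $\delta>0$ such that
\begin{equation}\label{eq:delta}
f\in\cF,\quad J(f,\eps)\ge\overline m/2\quad\Longrightarrow\quad f\in\cF_\delta.
\end{equation}
Fix $\theta<\min\{\theta_0,\overline m/2\}$, and take $N,\rho_0$ from Lemma \ref{lem:trans}. Choose $\eps_0$ so that the last term of \eqref{eq:grid} is at most $\theta$ for $\eps\le\eps_0$.

Let $\eps\le\eps_0$. By the definition of $\overline m$, there are $\rho_\eps\le\rho_0$ and $f_\eps\in\cF_\delta$ with $J(f_\eps,\rho_\eps\eps)\ge\overline m-\theta$. Choose a grid for which \eqref{eq:grid} holds. The vectors $(p_a(f_\eps,\eps))_a$, $\eps\le\eps_0$, form a bounded set in a finite-dimensional space. So there is a finite set $\mathcal E\subset(0,\eps_0]$ whose vectors are $\theta$-dense among them in the $\ell^1$-norm.

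For any $\eps\le\eps_0$, choose $\eps^*\in\mathcal E$ whose vector is within $\theta$ of that of $\eps$. Apply Lemma \ref{lem:trans} with $f=f_\eps$, $f^*=f_{\eps^*}$ and $\rho=\rho_{\eps^*}$. It gives
$$m(\rho_{\eps^*}\eps)\ge\overline m-C\theta.$$
As $\rho_{\eps^*}$ takes only finitely many values and $\theta$ is arbitrary, the theorem follows.\qed

\section{Change of scale and the proof of Theorem \ref{thm:convex}}\label{sec:scale}

Put $T:=\log(1/\eps)$. We construct two opposite deformations of $f$, of size $O(1/T)$. On the part of the boundary that carries $J(f,\eps)$ they multiply harmonic measure by $e^{\phi}$ and $e^{-\phi}$, and their first-order effects on Euclidean size cancel. All estimates are uniform in $f\in\cF_\delta$ and $|\phi|\le L$.

\subsection{A deformation of the half-plane}
Let
$$E_0:=\{x\in\mathbb R:|F'(x+i\eps)|^t\ge\eps^{-\beta/2}\}.$$
The points with $x\notin E_0$ contribute at most $C\eps^{\beta/2}$ to \eqref{eq:J}. So we may assume that $E_0\neq\emptyset$. Let $E$ be the $\eps$-neighbourhood of $E_0$, and put
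$$H(z):=\frac1{2\pi}\int_{E\cap[0,2\pi]}\frac{e^{is}+e^{iz-\eps}}{e^{is}-e^{iz-\eps}}\,ds.$$
By \eqref{eq:dlow} and \eqref{eq:makarov}, $0<H(i\infty)\le\eps^c$ for small $\eps$. In $\overline\HH$ we have $\re H>0$ and $|H|\le CT$. Also $\re H\ge c$ at the points of $\HH$ within distance $10\eps$ of $E_0$.

The function $b:=\log(H/H(i\infty))$ is $2\pi$-periodic, vanishes at $i\infty$, and satisfies $|\im b|\le\pi/2$ and $y|b'|\le1$. Put $\kappa:=\phi/|\log H(i\infty)|$. Then
\begin{equation}\label{eq:kappa}
\kappa=O(1/T),\qquad\kappa b=\phi+O\Bigl(\frac{\log T}T\Bigr)\quad\text{within distance $10\eps$ of }E_0.
\end{equation}

For real $\lambda$, let $\psi_\lambda$ be a primitive of $e^{\lambda b}$. Then $\psi_\lambda(z)-z$ is periodic and bounded. Define
$$\varphi_\lambda(z):=\re\psi_\lambda(z)+iy\re\psi_\lambda'(z).$$
With $\alpha:=\im b$ and $p+iq:=yb'$, its Jacobian matrix is
\begin{equation}\label{eq:jacobian}
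e^{\lambda\re b}\begin{pmatrix}\cos\lambda\alpha&-\sin\lambda\alpha\\ \lambda(p\cos\lambda\alpha-q\sin\lambda\alpha)&\ \cos\lambda\alpha-\lambda(p\sin\lambda\alpha+q\cos\lambda\alpha)\end{pmatrix}.
\end{equation}
The functions $\alpha,p,q$ are bounded by absolute constants. So there is an absolute $\lambda_0>0$ such that the Beltrami coefficient $\mu_\lambda$ of $\varphi_\lambda$ extends holomorphically to complex $|\lambda|\le\lambda_0$, with $|\mu_\lambda|\le C|\lambda|\le1/2$. For real $|\lambda|\le\lambda_0$, the map $\varphi_\lambda$ is a proper local diffeomorphism of $\HH$ into itself, and hence a homeomorphism onto $\HH$. It commutes with the translation by $2\pi$.

\subsection{The induced deformation of the domain}
Let $\Phi_\lambda$ be the quasiconformal map of $\mathbb C$ that fixes $0$ and $1$, has Beltrami coefficient zero on $K$, and is such that $\Phi_\lambda\circ F$ has Beltrami coefficient $\mu_\lambda$. We use the following standard facts \cite{AIM}. The map $\Phi_\lambda$ depends holomorphically on $\lambda$. Quasiconformal maps that fix $0$ and $1$ and have $|\mu|\le1/2$ are uniformly bi-H\"older on bounded sets. They tend to the identity locally uniformly as $\|\mu\|_\infty\to0$.

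The functions
$$F^\pm:=\Phi_{\pm\kappa}\circ F\circ\varphi_{\pm\kappa}^{-1}$$
are analytic, and correspond to conformal maps $f^\pm$ onto $\Phi_{\pm\kappa}(\Omega)$. We have $\Phi_{\pm\kappa}\to\mathrm{id}$, and the capacity of continua is continuous in the Hausdorff metric by \eqref{eq:beurling}. So in both classes $f^\pm$ is normalized by a dilation with factor $1+o(1)$ and a rigid motion. Thus
\begin{equation}\label{eq:mpm}
m(e^{\pm\phi}\eps)\ge J(f^\pm,e^{\pm\phi}\eps)-o(1).
\end{equation}

Fix $z=x+iy$ with $x\in E_0$ and $\eps\le y\le2\eps$. Put $w:=F(z)$, $d:=d(w)$ and
$$a_\lambda(z):=\log\frac{|\Phi_\lambda(w+d)-\Phi_\lambda(w)|}{d}.$$
This function is harmonic in $\lambda$ and vanishes at $\lambda=0$. Since $d\ge c\eps^2$, the H\"older estimates give $|a_\lambda|\le CT$ for $|\lambda|\le\lambda_0$. Hence
\begin{equation}\label{eq:cancel}
a_{\pm\kappa}=O(T|\kappa|)=O(1),\qquad a_\kappa+a_{-\kappa}=O(T\kappa^2)=o(1).
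\end{equation}

Let $z^\pm:=\varphi_{\pm\kappa}(z)$ and $y^\pm:=\im z^\pm$. By \eqref{eq:kappa} and \eqref{eq:jacobian}, $y^\pm=e^{\pm\phi}y(1+o(1))$, and the Jacobian matrix of $\varphi_{\pm\kappa}$ is $e^{\pm\phi}(\mathrm{Id}+o(1))$ throughout $D(z,y)$. Furthermore,
$$\frac{\Phi_{\pm\kappa}(w+d\zeta)-\Phi_{\pm\kappa}(w)}{\Phi_{\pm\kappa}(w+d)-\Phi_{\pm\kappa}(w)}=\zeta+o(1)$$
locally uniformly in $\zeta$, because the left side fixes $0$ and $1$ and has Beltrami coefficient $o(1)$. Combining these facts, we find for $|\zeta|\le1/2$ that
$$F^\pm(z^\pm+y^\pm\zeta)-F^\pm(z^\pm)=c^\pm\,yF'(z)\{F_z(\zeta)+o(1)\},\qquad|c^\pm|=e^{a_{\pm\kappa}}.$$
Consequently,
\begin{gather*}
|(F^\pm)'(z^\pm)|=e^{a_{\pm\kappa}\mp\phi}|F'(z)|(1+o(1)),\\
\Theta\bigl(F^\pm_{z^\pm},y^\pm/(e^{\pm\phi}\eps)\bigr)=\Theta(F_z,y/\eps)+o(1).
\end{gather*}
We substitute $z^\pm=\varphi_{\pm\kappa}(z)$ in \eqref{eq:J} and use Theorem \ref{thm:order}\,(i) to bound the errors. Since $(\beta-1)+2-t=\tau$, the result is
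$$J(f^\pm,e^{\pm\phi}\eps)\ge\eps^{\beta-1}\int_{E_0\cap[0,2\pi]}\int_\eps^{2\eps}e^{ta_{\pm\kappa}\pm\tau\phi}\,|F'|^t\,\Theta(F_z,y/\eps)\,dy\,dx-o(1).$$
By \eqref{eq:cancel}, the two exponential factors have product $1+o(1)$, so their sum is at least $2-o(1)$. Adding the two inequalities and using \eqref{eq:mpm} proves Theorem \ref{thm:convex}.\qed

\section{Proof of the main theorems}\label{sec:main}

\begin{theorem}\label{thm:general}
For every $\Theta$ as in Section \ref{sec:prelim}, the limit $\lim_{\eps\to0}m(\eps)$ exists and is finite.
\end{theorem}

\begin{proof}
We may assume that $\overline m>0$. Let $0<\eta<\overline m/4$. For small $\eps$, take $\eps'$ from Theorem \ref{thm:gaps}, and $f\in\cF$ with $J(f,\eps')\ge\overline m-2\eta$. By \eqref{eq:delta}, $f\in\cF_\delta$. Theorem \ref{thm:convex}, applied at the scale $\eps'$ with $e^\phi=\eps/\eps'$, gives
$$m(\eps)\ge2(\overline m-2\eta)-m(\eps'^2/\eps)-o(1)\ge\overline m-4\eta-o(1).\qedhere$$
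\end{proof}

Fix a continuous function $\chi\ge0$, supported in $[1,2]$, with integral $1$.

\subsection{Proof of Theorem \ref{thm:means}}
Take $\Theta(h,s):=\chi(s)\,|h'(-i+i/s)|^t$. Then $J(f,\eps)=\eps^\beta I(f,\eps)$. The limit exists by Theorem \ref{thm:general}, and is positive by Theorem \ref{thm:order}\,(iii).\qed

\subsection{Proof of Theorems \ref{thm:sigma} and \ref{thm:bounded}}
Now $t=1$ and $\beta=\tau=\gamma$. Put $X_n:=2\pi n^{1-\gamma}B_n$ if $\cF=\Sigma$, and $X_n:=2\pi n^{1-\gamma}A_n$ if $\cF=S_1$. For $f\in\cF$ let
$$g(x):=F'(x+i/n)\,e^{-in(x+i/n)}.$$
Then $\int_0^{2\pi}|g|\le Cn^\gamma$, and $n^\gamma X_n=\sup_{f\in\cF}\bigl|\int_0^{2\pi}g\bigr|$. In particular, $X_n$ is bounded.

\begin{lemma}\label{lem:phase}
Let $\vartheta$ be analytic, bounded and $2\pi$-periodic in $\HH$, with $0\le\im\vartheta\le1$ and $|\vartheta'|\le n/2$. Then, for every $f\in\cF$,
$$\Bigl|\int_0^{2\pi}g(x)\,e^{i\vartheta(x+i/n)}\,dx\Bigr|\le e^{1/n}n^\gamma X_n.$$
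\end{lemma}

\begin{proof}
For $\zeta\in\HH$, the map $z\mapsto\zeta+\vartheta(z)/n$ is a contraction of $\{\im z\ge\im\zeta\}$. Its fixed point $h(\zeta)$ defines a univalent map $h:\HH\to\HH$ that commutes with the translation by $2\pi$. If $\cF=S_1$, then $F\circ h$ corresponds to a function in $S_1$. If $\cF=\Sigma$, it corresponds to $af_1+b$, with $f_1\in\Sigma$ and $|a|=e^{\im\vartheta(i\infty)/n}$. Finally, by Cauchy's theorem, the integrals over a period satisfy
$$\int(F\circ h)'(\zeta)\,e^{-in\zeta}\,d\zeta=\int F'(z)\,e^{-inz}e^{i\vartheta(z)}\,dz.\qedhere$$
\end{proof}

For $L\ge2$ we introduce a local version of the coefficient:
$$V_L(f,n):=n^{-\gamma}\int_0^{2\pi}\Bigl|\frac1L\int_0^Lg(x+u/n)\,du\Bigr|\,dx.$$
It equals $J(f,L^2/n)$ for the choice
$$\Theta(h,s):=e\,L^{-2\gamma-1}\chi(s)\,\Bigl|\int_0^Lh'\Bigl(-i+\frac{u+i}{sL^2}\Bigr)e^{-iu}\,du\Bigr|,$$
in which the argument of $h'$ stays in a compact subset of $\D$. By Theorem \ref{thm:general}, $\sup_fV_L(f,n)$ has a limit $v_L$ as $n\to\infty$. The triangle inequality gives
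\begin{equation}\label{eq:limsup}
\limsup_{n\to\infty}X_n\le v_L.
\end{equation}

\begin{lemma}\label{lem:align}
For large $L$ we have $\displaystyle\liminf_{n\to\infty}X_n\ge v_L-C\,\frac{\log\log L}{\log L}$.
\end{lemma}

\begin{proof}
Let $n\ge2L^2$ and $f\in\cF$. Integrals of $g$ are taken within one period. Put
$$E_0:=\{x\in\mathbb R:|F'(x+i/n)|\ge L^{\gamma/2}|F'(x+iL/n)|\},$$
and let $E$ be the $1/n$-neighbourhood of $E_0$. Theorem \ref{thm:order}\,(i), at the height $L/n$, and \eqref{eq:makarov} give
\begin{equation}\label{eq:sparse}
\int_{\mathbb R\setminus E_0}|g|\le CL^{-\gamma/2}n^\gamma,\qquad|E\cap R|\le CL^{-4a}|R|
\end{equation}
for every interval $R$ of length $L/n$. Here $a\in(0,1/4)$ is an absolute constant.

Starting from a point $x_0$, cut a period into intervals $R_j$ of length $L/n$ and one shorter interval, and extend the partition periodically. Let $Z$ be the set of points within $L^{1-2a}/n$ of an endpoint. Averaging over $x_0$, we find a partition for which
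\begin{equation}\label{eq:partition}
\sum_j\Bigl|\int_{R_j}g\Bigr|-2\int_Z|g|\ge n^\gamma\bigl\{V_L(f,n)-CL^{-2a}-CL/n\bigr\}.
\end{equation}
Let $\alpha:\mathbb R\to[0,2\pi)$ be periodic and constant on each $R_j$, with $\int_{R_j}ge^{i\alpha}=|\int_{R_j}g|$. We construct an analytic function that is close to $\alpha$ above $E_0\setminus Z$.

Put $\lambda:=2\pi/(a\log L)$, so that $1\le e^{\alpha/\lambda}\le L^a$. For $y>-1/n$ define
$$H(z):=1+\frac i\pi\int_E\Bigl(\frac1{z-s+i/n}-\frac1{z-s+i(L+1)/n}\Bigr)e^{\alpha(s)/\lambda}\,ds.$$
This function is analytic and periodic, and is bounded in $\HH$. The real part of the kernel is a difference of two Poisson kernels. The second has height at least $L/n$, so by \eqref{eq:sparse} it contributes at most $CL^{-3a}\le1/2$. Thus $\re H\ge1/2$ for $y>-1/n$, and therefore $|H'/H|\le n$ in $\HH$. It follows that, for large $L$, the function
$$\vartheta:=\lambda(\log H+i\pi/2)$$
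satisfies the hypotheses of Lemma \ref{lem:phase}.

Let $x\in R_j\cap E_0\setminus Z$ and $z=x+i/n$. Since $E\cap R_j$ contains $(x-1/n,x+1/n)$, we have $\re H(z)\ge c\,e^{\alpha(x)/\lambda}$. The modulus of the kernel has integral at most $C\log L$ over $R_j$. Outside $R_j$ it is at most
$$\min\Bigl\{nL^{2a-1},\ \frac{L}{n(x-s)^2}\Bigr\}.$$
By \eqref{eq:sparse}, its integral over $E\setminus R_j$ is then at most $CL^{-2a}$. Hence $|H(z)|\le Ce^{\alpha(x)/\lambda}\log L$. These bounds give
$$|\vartheta(x+i/n)-\alpha(x)|\le C\,\frac{\log\log L}{\log L},\qquad x\in E_0\setminus Z.$$
Elsewhere $|e^{i\vartheta}-e^{i\alpha}|\le2$. From Lemma \ref{lem:phase}, \eqref{eq:sparse} and \eqref{eq:partition} we conclude that
$$e^{1/n}X_n\ge V_L(f,n)-C\,\frac{\log\log L}{\log L}-\frac{CL}n.$$
Take the supremum over $f$ and let $n\to\infty$.
\end{proof}

Letting $L\to\infty$ in \eqref{eq:limsup} and Lemma \ref{lem:align}, we see that $X_n$ converges.

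It remains to show that the limit is positive. Let $p$ be a trigonometric polynomial of degree at most $n$, with $|p|\le1$ on $\mathbb R$. By Bernstein's inequality, Lemma \ref{lem:phase} applies to $\vartheta(z)=\{i+se^{inz}p(z)\}/4$ for all complex $|s|\le1$. Cauchy's estimate for the derivative at $s=0$ gives
$$\Bigl|\int_0^{2\pi}F'(x+i/n)\,p(x+i/n)\,dx\Bigr|\le Cn^\gamma X_n.$$
By duality, the $n$th Fej\'er mean $\sigma_n$ of the trigonometric series of $F'$ has $L^1$-norm at most $Cn^\gamma X_n$. The Abel mean of that series is $(1-r)^2\sum_n(n+1)r^n\sigma_n$. With $r=e^{-y}$ it differs from $F'(x+iy)$ by $O(1)$. Therefore
$$\sup_{f\in\cF}I(f,y)\le C+Cy^2\sum_{n\ge1}n^{1+\gamma}e^{-ny}X_n.$$
If $X_n\to0$, the right side is $o(y^{-\gamma})$, contrary to Theorem \ref{thm:order}\,(iii).\qed

\section{Applications}\label{sec:appl}

\subsection{Comparison of the two coefficient problems}
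Theorems \ref{thm:sigma} and \ref{thm:bounded} remove the factor $\log^2n$ from the theorem of Carleson and Jones.

\begin{corollary}
The ratio $A_n/B_n$ tends to a finite positive limit.
\end{corollary}

\subsection{The length of Green lines}
For $t=1$, the quantity $I(f,\eps)$ is the length of the level line $\{G=\eps\}$. Theorem \ref{thm:means} thus has the following geometric form.

\begin{corollary}
There is a constant $0<C_*<\infty$ such that, as $\eps\to0$,
$$\sup_K\frac{\operatorname{length}\{G_K=\eps\}}{\operatorname{cap}(K)}=C_*\,\eps^{-\gamma}\{1+o(1)\}.$$
Here $K$ ranges over all nondegenerate plane continua, and $G_K$ is the Green function with pole at infinity.
\end{corollary}

\subsection{The Bergman shift}
Let $p_0,p_1,\ldots$ be the Bergman polynomials of a Jordan domain $D$, that is, the orthonormal polynomials for area measure on $D$ with positive leading coefficients. Suppose that $\partial D$ is piecewise analytic without cusps. Saff and Stylianopoulos \cite{SS} proved that then $\langle zp_k,p_{k-n}\rangle\to b_n$ as $k\to\infty$, where $b_n$ is the coefficient of $w^{-n}$ in the exterior conformal map. Every $f\in\Sigma$ is the limit of the maps $f(rw)/r$, $r>1$, whose boundary curves are analytic. Theorem \ref{thm:sigma} therefore gives the exact law for the distant diagonals of the Bergman shift, which measure how far the polynomials are from satisfying a recurrence of fixed length.

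\begin{corollary}
As $n\to\infty$,
$$\sup_D\ \lim_{k\to\infty}\frac{|\langle zp_k,p_{k-n}\rangle|}{\operatorname{cap}(\partial D)}=C_\Sigma\,n^{\gamma-1}\{1+o(1)\},$$
where $D$ ranges over the Jordan domains with piecewise analytic boundary without cusps.
\end{corollary}

\end{document}
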